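\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\def \P {\mathbb{P}}
\def \Q {\mathbb{Q}}
\def \C {\mathbb{C}}
\def \Z {\mathbb{Z}}
\def \F {\mathbb{F}}
\def \E {\mathbb{E}}
\def \AA {\mathcal{A}}
\def \LL {\mathcal{L}}
\def \OO {\mathcal{O}}
\def \Alt {\mathfrak{A}}
\def \Sym {\mathfrak{S}}
\def \ge {\geqslant}
\def \le {\leqslant}
\def \eps {\varepsilon}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Pic}{\operatorname{Pic}}
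\newcommand{\vol}{\operatorname{vol}}
\newcommand{\fpr}{\operatorname{fpr}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\MA}{\operatorname{MA}}

\title{A Jordan property for rational maps that are not Galois}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every dimension an indecomposable rational map of large
degree from a rationally connected variety comes from an isogeny of tori or
abelian varieties, unless its monodromy group involves a large alternating
group. In particular, every rational selfmap of $\P^n$ that is solvable by
radicals is a composition of such maps and of maps whose degree is bounded in
terms of $n$. We also obtain a version for arbitrary varieties.
\end{abstract}

\maketitle

Varieties are irreducible and defined over $\C$ unless another field is
mentioned. A \emph{fibration} is a dominant rational map with geometrically
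irreducible generic fiber. A point counts as a variety of general type.

\section{Introduction}
\label{section:intro}

Let $X$ be a variety of dimension $n$. Yu.\,Prokhorov and C.\,Shramov
\cite{PS14}, \cite{PS16} described the large finite subgroups of $\Bir(X)$,
assuming the boundedness of terminal Fano varieties, which was later proved by
C.\,Birkar \cite{Birkar}. For instance, if $X$ is rationally connected, such a
subgroup is abelian up to an index bounded in terms of $n$. These are results
about the subfields over which $\C(X)$ is a finite Galois extension. Most
subfields of finite index are not of this kind, which suggests the following.

\begin{question}\label{question:main}
What is the structure of a dominant rational map $f\colon X\dashrightarrow Y$
of large finite degree?
\end{question}

We denote by $Z$ the Galois closure of $f$, so that birationally $X=Z/H$ and
$Y=Z/G$. The group $G$, with its action on $G/H$, is the \emph{monodromy
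group} of $f$. The map $f$ is \emph{indecomposable} if it is not a composition
of two maps of degree greater than~$1$, i.\,e. if $G$ is primitive. It is
\emph{solvable by radicals} if $G$ is solvable. A group \emph{involves} the
alternating group $\Alt_r$ if $\Alt_r$ is a quotient of one of its subgroups.

\begin{definition}\label{definition:isogeny}
A \emph{reduction} of $f$ is a map $f_0\colon Z_0/H\dashrightarrow Z_0/G$, where
$\C(Z_0)\subset\C(Z)$ is a $G$-invariant subfield with a faithful action of
$G$. Thus $f$ is a base change of $f_0$.

We say that $f$ \emph{comes from an isogeny} if for some reduction there is a
$G$-equivariant fibration $Z_0\dashrightarrow B$ such that
\begin{itemize}
\item its generic fiber is birational to a torsor under a torus or an abelian
variety $\AA$ over $\C(B)$, and $G$ normalizes the action of $\AA$;
\item $G=V\rtimes H$, where $V\subset\AA(\C(B))$ acts by translations.
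\end{itemize}
In this case $f_0$ is the quotient by $H$ of the isogeny of torsors
$Z_0\dashrightarrow Z_0/V$.
\end{definition}

Powers, Chebyshev polynomials and Latt\`es maps are examples on $\P^1$. Another
example is multiplication by a prime $p$ on a general rational elliptic surface
with a section; its monodromy group is $(\Z/p\Z)^2\rtimes\SL_2(\F_p)$. At the
other extreme, a general rational function on $\P^1$ has symmetric monodromy.
Our main result says that every large indecomposable map resembles one of these
two types.

\begin{theorem}\label{theorem:RC}
For all $n$ and $r$ there is a constant $d(n,r)$ with the following property.
Let $X$ be a rationally connected variety of dimension $n$, and let
$f\colon X\dashrightarrow Y$ be an indecomposable map of degree greater than
$d(n,r)$. Then either the monodromy group of $f$ involves $\Alt_r$, or $f$ comes
from an isogeny. In the latter case $V\simeq(\Z/p\Z)^m$ for a prime $p$ and
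some $m\le 2n$.
\end{theorem}

No assumption is made on $Y$, on the indeterminacy of $f$, or on the
singularities of its branch locus.

\begin{corollary}\label{corollary:radicals}
Let $X$ be a rationally connected variety of dimension $n$, for example $\P^n$.
Every map $X\dashrightarrow Y$ solvable by radicals is a composition of maps of
degree bounded in terms of $n$ and of maps that come from isogenies.
\end{corollary}

\begin{corollary}\label{corollary:factors}
Let $X$ be a rationally connected variety of dimension $n$. If the monodromy
group of a map $X\dashrightarrow Y$ does not involve $\Alt_r$, then each of its
non-abelian composition factors either has order bounded in terms of $n$ and
$r$, or is a subquotient of $\GL_{2n}(\F_p)$ for some prime $p$.
\end{corollary}

For arbitrary $X$ there is exactly one more possibility. By $\vol(X)$ we mean
the volume of the canonical class of a smooth projective model of $X$.

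\begin{theorem}\label{theorem:main}
For all $n$ and $r$ there are constants $d(n,r)$ and $c(n,r)>0$ with the
following property. Let $X$ be any variety of dimension $n$, and let
$f\colon X\dashrightarrow Y$ be an indecomposable map of degree $d>d(n,r)$ whose
monodromy group does not involve $\Alt_r$. Then one of the following holds.
\begin{itemize}
\item[(i)] The map $f$ comes from an isogeny, and $V\simeq(\Z/p\Z)^m$ with
$m\le 2n$.
\item[(ii)] The map $f$ has a reduction $X_0\dashrightarrow Y_0$ such that $X_0$
is of general type and $\vol(X_0)\ge c(n,r)\,d$.
\end{itemize}
For fixed $X$ and $r$, the degree $d$ in case~(ii) is bounded.
\end{theorem}

\begin{remark}
For curves these results are known. J.\,F.\,Ritt \cite{Ritt} classified
the rational functions of prime degree that are solvable by radicals.
R.\,Guralnick and J.\,Thompson \cite{GT} conjectured that only finitely many
simple groups other than cyclic and alternating ones are composition factors of
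monodromy groups of covers of given genus. The proof was completed in
\cite{FM}, and a classification in large degree is given in \cite{NZ}. That
theory rests on the Riemann--Hurwitz formula and on generation by branch
cycles. In higher dimension a ramification divisor of large degree need not be
big, and there is no comparable description of fundamental groups. The volume
bound in case~(ii) is a non-Galois counterpart of the bound of \cite{HMX} for
automorphism groups.
\end{remark}

\begin{remark}
We do not prove the full analog of the Guralnick--Thompson conjecture, since we
say nothing about the groups that involve large alternating groups;
see~\S\ref{section:discussion}. Our constants are not explicit. The
classification of finite simple groups is used only in
Lemma~\ref{lemma:product-structure}, and is not needed for
Corollary~\ref{corollary:radicals}.
\end{remark}

\smallskip
The paper is organized as follows. In~\S\ref{section:groups} we show that our
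permutation groups either have small fixed point ratios or preserve a product
structure with many factors. In~\S\ref{section:preliminaries} we collect
geometric and analytic tools. In~\S\ref{section:sparse} we prove that
ramification with inertia in a sparse subset of $G$ is negligible, using a
plurisubharmonic function on a space of loops. In~\S\ref{section:special} we
study finite groups acting on varieties that are not of general type.
In~\S\ref{section:products} we treat product actions by choosing the subgroup
$H$ at random. In~\S\ref{section:proofs} we prove the results stated above, and
in~\S\ref{section:discussion} we list open questions.

Several ideas are borrowed. Fixed point ratios are the standard tool for
curves. The study of base loci in~\S\ref{section:special} follows
\cite{EKL}, \cite{HK} and \cite{AI}. The idea of examining local positivity on
diagonal quotients of Cartesian powers, used in the same section, comes from
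OpenAI's series of papers on indices of Calabi--Yau varieties, which includes
\cite{OpenAI}.

\section{Permutation groups}
\label{section:groups}

For a permutation $g$ of a finite set $\Omega$ we denote by $\fpr(g)$ the
proportion of points fixed by $g$. We say that $G$ \emph{preserves a product
structure} $\Omega=\Gamma^k$, where $|\Gamma|\ge 2$, if
$G\subset\Sym(\Gamma)\wr\Sym_k$. A primitive group is then transitive on the $k$
coordinates. The \emph{support} of $g$ is the set of coordinates that $g$ moves
or acts on non-trivially. Suppose that $|\Gamma|\le c$ and that the support of
$g\neq 1$ has $s$ elements. Counting fixed points cycle by cycle gives
\begin{equation}\label{eq:support}
\fpr(g)\le 1-1/c\qquad\text{and}\qquad \fpr(g)\le(1-1/c)^{s/2}.
\end{equation}

Statements like the next one are familiar in the theory of permutation groups
(cf.~\cite{LS}, \cite{GSS}).

\begin{lemma}\label{lemma:product-structure}
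For all $r$ and $\eps>0$ there is a constant $c$ with the following property. If
a primitive group $G$ does not involve $\Alt_r$ and contains an element $g\neq1$
with $\fpr(g)>\eps$, then $G$ preserves a product structure $\Gamma^k$ with
$|\Gamma|\le c$.
\end{lemma}
\begin{proof}
Choose a product structure with maximal $k\ge1$. If $g$ moves a coordinate, then
$|\Gamma|<1/\eps$. Otherwise the primitive group induced on $\Gamma$ satisfies
our hypotheses too. Thus we may assume that $k=1$, and must bound $|\Omega|$. We
may also assume that $g$ has prime order. By the O'Nan--Scott theorem
\cite[Chapter~4]{Cameron} there are three cases.

Suppose that $G$ is almost simple. Its socle has bounded order, or is of Lie
type of bounded rank over some $\F_q$. Fixed point ratios of such groups tend to
zero as $q\to\infty$ by \cite{LS}. So $|G|$ is bounded.

Suppose that $G$ is of diagonal type. Then $\Omega=T^l/T$ for a non-abelian
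simple group $T$, and $G$ permutes the $l$ factors primitively if $l\ge3$. After
conjugation $g=(\alpha,\sigma)\in\Aut(T)\times\Sym_l$. If $\sigma=1$, then
$\fpr(g)=[T:C_T(\alpha)]^{1-l}$, which bounds $|T|$ and $l$. If $l\ge3$ and
$\sigma$ moves $s>0$ factors, counting cycles gives $\fpr(g)\le|T|^{-s/4}$. This
bounds $|T|$ and $s$. It also bounds $l$, by Jordan's theorem that a primitive
group of degree $l$ which does not contain $\Alt_l$ has minimal degree tending
to infinity with $l$. If $l=2$ and $\sigma\ne1$, the fixed points of $g$ give
distinct solutions of $x^2=1$ in $T\rtimes\langle\alpha\rangle$. There are
$o(|T|)$ of these by the Frobenius--Schur formula, so $|T|$ is bounded.

Finally, suppose that $G=V\rtimes H$ is affine, with $H$ a primitive linear
group. We may assume that $g\in H$, so that $|[V,g]|<1/\eps$. Call an element
$x\in H$ \emph{small} if $x\neq1$ and $|[V,x]|$ is bounded in terms of $\eps$.
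Since $|[V,[x,y]]|\le|[V,x]|^2$, this property survives a bounded number of
non-trivial commutators. Every normal subgroup of $H$ acts homogeneously on $V$.
In particular, an abelian normal subgroup acts freely on $V\setminus\{0\}$, and
we are done if it contains a small element.

This happens if $g$ centralizes the generalized Fitting subgroup of $H$, for
then $g$ lies in its center. Otherwise a commutator gives a small element of a
normal $q$-subgroup $Q$, or of the layer $E(H)$. The group $Q$ has a
characteristic self-centralizing subgroup of class at most $2$ (a Thompson
critical subgroup), and at most two more commutators give a small element in the
center of this subgroup. A small element of $E(H)$ is central in $E(H)$, or has
a commutator that is a non-central element of a component $T$. In the last case
$T$ has bounded order or bounded Lie rank, so it is generated by a bounded
number of conjugates of this commutator \cite{GS}. Thus $|[V,T]|$ is bounded,
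and $[V,T]=V$ because $E(H)$ acts homogeneously.
\end{proof}

\begin{lemma}\label{lemma:blocks}
Let $K\subset\Sym_k$ be a transitive group that does not involve $\Alt_r$, and
let $1\le s<k$. Then $K$ has a system of blocks, of size bounded in terms of $r$
and $s$, such that every element moving at most $s$ points preserves each block.
\end{lemma}
\begin{proof}
In a maximal chain of blocks take consecutive blocks $\beta\subset\beta'$ with
$|\beta|\le s<|\beta'|$. An element moving at most $s$ points preserves all
translates of $\beta'$. If $|\beta'|/|\beta|$ is large in terms of $r$ and $s$,
it also preserves all translates of $\beta$, by Jordan's theorem quoted above.
So $\beta$ or $\beta'$ works.
\end{proof}

\section{Quotients and Riemann domains}
\label{section:preliminaries}

We write $D\preceq D'$ if $D'-D$ is pseudo-effective. Let a finite group $G$ act
faithfully on a smooth projective variety $Z$ of dimension $n$. For a subgroup
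$B\subset G$ and a prime divisor $E$, let $B_E\subset B$ be the cyclic subgroup
fixing $E$ pointwise. Put
$$R_B=\sum_E(|B_E|-1)E,\qquad K_B=K_Z-R_B.$$
Thus $K_B$ is the pull-back of $K_{Z/B}$. We will tacitly replace $Z$ by higher
smooth $G$-models, so that the finitely many rational maps under discussion are
morphisms. In particular, we assume that every $Z/B$ has a birational morphism
to a smooth projective variety. Then
\begin{equation}\label{eq:volume}
\vol(K_B)=|B|\vol(Z/B).
\end{equation}

\begin{theorem}[{\cite[Theorem~1.4]{HMX}}]\label{theorem:HMX}
There are constants $v_0>0$ and $m_0$, depending only on $n$, such that if $Z$
is of general type, then $\vol(Z)\ge v_0|G|$, and the $G$-invariant sections of
$m_0K_Z$ define a generically finite map.
\end{theorem}

We normalize $dd^c$ so that $dd^c\log|s|$ is the divisor of a holomorphic
function $s$, and abbreviate ``plurisubharmonic'' to ``psh''. Let $\theta$ be a
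smooth closed real $(1,1)$-form in a big class on a projective manifold of
dimension $N$. For a $\theta$-psh function $\varphi$ put
$\theta_\varphi=\theta+dd^c\varphi$. Products of currents are always the
non-pluripolar products of \cite{BEGZ}. They are multilinear, and local in the
plurifine topology.

\begin{theorem}\label{theorem:psh}
Let $\varphi,\varphi',\varphi_1,\ldots,\varphi_N$ be $\theta$-psh functions. Put
$m=\int\theta_\varphi^N$ and $m'=\int\theta_{\varphi'}^N$.
\begin{itemize}
\item[(i)] \textup{(\cite{WN})} If $\varphi\le\varphi'+O(1)$, then
$m\le m'\le\vol(\theta)$.
\item[(ii)] \textup{(\cite{DDL1})} One has
$\int\theta_{\varphi_1}\wedge\ldots\wedge\theta_{\varphi_N}\ge
\prod_i\big(\int\theta_{\varphi_i}^N\big)^{1/N}$.
\item[(iii)] \textup{(\cite[Lemma~4.3]{DDL2})} If $\varphi\le\varphi'$, $b>1$
and $b^N(m'-m)<m'$, then there is a $\theta$-psh function $\psi$ with
$\psi+(b-1)\varphi'\le b\varphi$.
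\end{itemize}
\end{theorem}

We will also use Siu's decomposition: if a $\theta$-psh function has Lelong
number at least $\nu_E$ along each prime divisor $E$, then
$\sum\nu_EE\preceq[\theta]$.

Now let $\pi\colon Z\to\P^n$ be a generically finite morphism, invariant under a
subgroup $A\subset G$. Let $h$ be the pull-back of a hyperplane, and let
$D\sim K_Z+(n+1)h$ be the ramification divisor of $\pi$. Choose
$\C^n\subset\P^n$ with a general hyperplane at infinity, and put
$Z^\circ=\pi^{-1}(\C^n)\setminus\Supp D$. Let $\bar Z\to\P^n$ be the finite part
of the Stein factorization of $\pi$.

For $B\subset A$ put $D_B=D-R_B$; this is the pull-back of the ramification
divisor of $Z/B\to\P^n$. Let $U_B\subset\bar Z/B$ be the largest open subset
that is \'etale over $\C^n$. It is affine by \cite[Tag~0ECD]{Stacks}. For
$z\in Z^\circ$ let $\delta_B(z)$ be the radius of the largest ball around
$\pi(z)$ over which $U_B\to\C^n$ has a section through the image of $z$. By
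Oka's theorem, $-\log\delta_B$ is psh. The index $1$ refers to the trivial
subgroup.

\begin{lemma}\label{lemma:radius}
Let $B$ and $B'$ be subgroups of $A$.
\begin{itemize}
\item[(i)] Let $E\subset Z\setminus Z^\circ$ be a prime divisor with local
equation $s$ and coefficient $j$ in $D_B$. Then $\delta_B\ge c|s|^{2j}$ near a
general point of $E$, for some $c>0$.
\item[(ii)] For $R<\delta_A(z)$ there is a subgroup $A(z,R)\subset A$ such that
$\delta_B(z)\ge R$ if and only if $A(z,R)\subset B$. In particular,
$\delta_{B\cap B'}=\min(\delta_B,\delta_{B'})$.
\end{itemize}
\end{lemma}
\begin{proof}
The variety $Z/B$ is smooth at a general point of the image of $E$, and there
the Jacobian of $Z/B\to\P^n$ is comparable to $|s|^j$. If $j=0$, this map is a
local isomorphism, and $\delta_B$ is bounded below, also when $E$ lies at
infinity. If $j>0$, the quantitative inverse function theorem shows that the map
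is injective on a ball of radius $c'|s|^j$, whose image contains a ball of
radius $c|s|^{2j}$. This proves~(i).

For~(ii), let $\mathcal U$ be the connected component containing $z$ of the
preimage in $\bar Z$ of the ball of radius $R$. Let $A(z,R)$ be its stabilizer.
Then $\mathcal U/A(z,R)$ is the ball. The image of $\mathcal U$ in $\bar Z/B$ is
a connected normal cover of the ball of degree $[A(z,R):A(z,R)\cap B]$, and it
has a section exactly when this degree is $1$.
\end{proof}

\section{Sparse ramification}
\label{section:sparse}

\begin{definition}
A subset $S\subset G$ is \emph{$\eps$-sparse} if $|S\cap C|\le\eps|C|$ for every
conjugacy class $C\subset G$.
\end{definition}

If $C$ is the class of $g$, then $|H\cap C|/|C|$ is the fixed point ratio of $g$
on $G/H$.

\begin{proposition}\label{proposition:sparse}
Let $\pi\colon Z\to\P^n$ be a $G$-invariant generically finite morphism with
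ramification divisor $D$. Let $k$ be a positive integer, and let
$\eps<(50k)^{-n(6k+1)}$. If $H$ and $A$ are subgroups of $G$ such that
$H\setminus A$ is $\eps$-sparse, then
$$R_H-R_{H\cap A}\preceq\frac2k\,D.$$
\end{proposition}
\begin{proof}
The group $G$ acts freely on $U_1$, and $U=U_1/G$ is affine and \'etale over
$\C^n$. The radius $\delta_1$ is defined in the same way on $U$. We use the
following observation. If a holomorphic map $\gamma$ to $\C^n$ has a lift
$\tilde\gamma$ to $U$, then every holomorphic map $\gamma'$ with
$|\gamma'-\gamma|<\delta_1(\tilde\gamma)$ has a lift homotopic to
$\tilde\gamma$.

\smallskip
\emph{Step 1: a psh function on a space of loops.}
For $z\in Z^\circ$ and $a=(a_1,\ldots,a_{6k})\in(\C^n)^{6k}$ put
$$\gamma_{z,a}(t)=\pi(z)+\sum_{i=1}^{6k}a_i(t^i-1).$$
Let $\tau(t)=(t-1)^2/4t$ and $\LL_R=\{t\in\C^*:|\tau(t)|<R\}$. The domain
$\LL_R$ is connected, and contains the unit circle if $R>1$. Let $R(z,a)$ be the
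supremum of those $R$ for which $\gamma_{z,a}$ has a lift $\LL_R\to U$ sending
$1$ to the image of $z$. By the observation above, $R(z,a)$ is lower
semicontinuous.

Embed $U$ as a closed subvariety of an affine space. The ring $\C[t,t^{-1}]$ is
free over $\C[\tau]$ with basis $1,t$. So the germ of the lift at $t=1$ is
uniquely written as
$$\sum_{i\ge0}\big(\alpha_i(z,a)+t\beta_i(z,a)\big)\tau(t)^i$$
with holomorphic vector-valued $\alpha_i$ and $\beta_i$. Since $U$ is closed,
$R(z,a)$ is the radius of convergence of $\sum(\alpha_i,\beta_i)\tau^i$. Hence
$$-\log R=\limsup_{i\to\infty}\frac1i\log|(\alpha_i,\beta_i)|.$$
This sequence is locally uniformly bounded above by the Cauchy estimates, so
$-\log R$ satisfies the sub-mean value inequality. Therefore
$$u=\max(-\log R,\ \log|a|),\qquad v=\max(u,-1)$$
are $G$-invariant psh functions on $Z^\circ\times\C^{6kn}$.

On $\LL_R$ with $R\le1$ one has $|\gamma_{z,a}-\pi(z)|\le C|a|\sqrt R$. It
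follows that
$$u\le 2\max(-\log\delta_1,0)+\log(1+|a|^2)+O(1).$$
Let $s_D$ be the canonical section of $\OO(D)$. Fix a $G$-invariant metric on
$\OO(D)$ with curvature $\theta_D$, and a $G$-invariant K\"ahler form $\omega$
on $Z$. On $P=Z\times\P^{6kn}$ put
$$\rho=4\log\|s_D\|-\log(1+|a|^2),\qquad
\theta=4\theta_D+\omega+3\omega_{FS}.$$
By Lemma~\ref{lemma:radius}(i), the function $v+\rho$ is locally bounded above
away from an analytic subset of codimension $2$ in $P$. So for every psh
function $w\le v$ on $Z^\circ\times\C^{6kn}$, the function $w+\rho$ extends to a
$\theta$-psh function on $P$. Write $\MA(w)=\theta_{w+\rho}^{\dim P}$. This
measure has positive mass, because $\theta_{w+\rho}\ge\omega+\omega_{FS}$.

\smallskip
\emph{Step 2: using sparseness.}
If $u(z,a)<0$, the lift of the unit circle is a loop in $U$. Its lift to $U_1$
starting at $z$ ends at $gz$ for some $g\in G$, and $g$ is locally constant in
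$(z,a)$. Thus $\{u<0\}$ is a disjoint union of open sets $W_g$, which $G$
permutes according to conjugation.

For $S\subset G$, let $u_S$ equal $u$ on $\bigcup_{g\in S}W_g$ and $v$
elsewhere. This function is psh. Indeed, on each $W_g$ it is $u$ or $v$, while
at any other point upper semicontinuity and the sub-mean value inequality follow
from $u\le u_S\le v$ and the equality $u=v$ at that point. All $u_S$ agree on
the plurifine open set $\{u>-1\}$. By locality,
$$\int\MA(v)-\int\MA(u_S)=\sum_{g\in S}e_g,\qquad
e_g=\int_{W_g}\big(\MA(v)-\MA(u)\big).$$
Taking $S=\{g\}$ and using Theorem~\ref{theorem:psh}(i), we get $e_g\ge0$.
Taking $S=G$, we get $\sum_{g\in G} e_g\le\int\MA(v)$. Moreover, $e_g$ is a
class function. Hence for $S=H\setminus A$ the difference above is at most
$\eps\int\MA(v)$. Theorem~\ref{theorem:psh}(iii) with $b=50k$, and the
inequality $v\ge-1$, give a $\theta$-psh function $\psi$ with
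\begin{equation}\label{eq:psi}
\psi\le\rho+50k\,u_S+50k.
\end{equation}

\smallskip
\emph{Step 3: loops around a divisor.}
Let $E$ be a component of $R_H-R_{H\cap A}$. Put $e=|H_E|$, and let $j$ be the
coefficient of $E$ in $D$. If $j\ge ke$, then the coefficient of $E$ in $R_H$ is
less than $j/k$. The components of this kind contribute at most $D/k$.

Suppose that $j<ke$. Near a general point of $E$ take coordinates $(s,x)$ in
which a generator $g$ of $H_E$ multiplies $s$ by $\exp(2\pi\sqrt{-1}/e)$ and
fixes $x$. Note that $g\in S$. Put $\sigma=s^e$ and write
$\pi=p(\sigma,x)=\sum p_i(x)\sigma^i$. The Jacobian of $p$ is a unit times a
power of $\sigma$ with exponent less than $k$. The region $\sigma\neq0$ maps to
$U$, and on it $\delta_1\ge c|\sigma|^{2k}$, as in the proof of
Lemma~\ref{lemma:radius}(i).

For $z=(s,x)$ put $a_i(z)=p_i(x)\sigma^i$. If $|a-a(z)|\le|\sigma|^{7k}$ and
$|\sigma|^{1/2}<|t|<|\sigma|^{-1/2}$, then
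$$|\gamma_{z,a}(t)-p(\sigma t,x)|=O\big(|\sigma|^{4k}+|\sigma|^{3k+1/2}\big).$$
For small $\sigma$ this is less than $c|\sigma|^{3k}\le c|\sigma t|^{2k}$. So
$\gamma_{z,a}$ has a lift over this annulus, homotopic to $t\mapsto(\sigma t,x)$
and with the same value at $t=1$. The annulus contains $\LL_R$ for
$R=|\sigma|^{-1/2}/5$, and $|a|=O(|\sigma|)$. Hence $(z,a)\in W_g$ and
$u_S(z,a)\le\frac12\log|\sigma|+O(1)$. By~\eqref{eq:psi},
$$\psi(z,a)\le25k\log|\sigma|+O(1)\qquad\text{for }|a-a(z)|\le|\sigma|^{7k}.$$

For fixed $z$, the function $\psi(z,a)+\frac32\log(1+|a|^2)$ is psh in $a$ and
is at most $3\log|a|+O(1)$ at infinity. Its maximum on a ball around $a(z)$ is
therefore a convex function of the logarithm of the radius, with slope at
most~$3$. It follows that for each fixed $a$
$$\psi(z,a)\le(25k-21k)\log|\sigma|+O(1)=4ke\log|s|+O(1).$$
Choose $a$ with $\psi(\cdot,a)\not\equiv-\infty$. Then $\psi(\cdot,a)$ is a
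$(4\theta_D+\omega)$-psh function on $Z$, with Lelong number at least $4ke$ along
each $E$ under consideration. Since $\omega$ can be arbitrarily small, we get
$\sum eE\preceq D/k$ for these components.
\end{proof}

\begin{corollary}\label{corollary:sparse}
For all $n$ and $\eta>0$ there is $\eps(n,\eta)\in(0,1)$ with the following
property. If $Z$ is of general type and $H\setminus A$ is
$\eps(n,\eta)$-sparse, then
$$K_H\succeq K_{H\cap A}-\eta K_Z.$$
\end{corollary}
\begin{proof}
By Theorem~\ref{theorem:HMX} we can choose $\pi$ with $h\preceq m_0K_Z$. Then
$D\preceq(1+(n+1)m_0)K_Z$, and Proposition~\ref{proposition:sparse} applies.
\end{proof}

\section{Groups acting on varieties not of general type}
\label{section:special}

In this section ``bounded'' means bounded in terms of the dimension.

\begin{proposition}\label{proposition:special}
Let a finite group $G$ act faithfully on a variety $Z$ that is not of general
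type. Then there is a $G$-equivariant fibration $Z\dashrightarrow B$ with
$\dim B<\dim Z$ such that the kernel $N$ of the action of $G$ on $B$ satisfies
one of the following.
\begin{itemize}
\item[(i)] The order of $N$ is bounded.
\item[(ii)] The generic fiber is birational to a torsor under a torus or an
abelian variety $\AA$ over $\C(B)$, the action of $\AA$ is normalized by $G$,
and translations form a subgroup of bounded index in $N$.
\end{itemize}
\end{proposition}

We will work on a geometric generic fiber, whose ground field is abstractly
isomorphic to $\C$. So let $\hat G$ be a group acting on a variety $W$ by
semilinear automorphisms. We call $W$ \emph{$\hat G$-simple} if every
$\hat G$-equivariant fibration of $W$ with a positive-dimensional base has
fibers of general type.

Let $W$ be normal and projective, let $N\subset\Aut(W)$ be a finite group, and
let $L$ be an ample $\Q$-divisor with $N$-invariant class. Denote by $\mu(W,N)$
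the supremum of multiplicities, at a very general point, of $N$-invariant
effective divisors $\Q$-linearly equivalent to $L$.

\begin{lemma}\label{lemma:volume}
Suppose that $W$ is $\hat G$-simple, and that $\hat G$ normalizes $N$ and
preserves the class of $L$. Suppose that $K_W+\Delta\sim_\Q\kappa L$ with
$\Delta\ge0$ and $0<\kappa\le1$. Then
$$L^w\ge c\,|N|\min\big(\mu(W,N),1\big)^w,$$
where $w=\dim W$, and $c>0$ depends only on $w$.
\end{lemma}
\begin{proof}
Put $\mu=\mu(W,N)$, and regard $L$ as a pull-back from $W/N$. For a very general
point $x$ and $0<t<\mu$, let $\Sigma_t(x)\subsetneq W$ be the common zero set of
all invariant sections of all multiples $jL$ with multiplicity greater than $tj$
at $x$. It grows with $t$. So there is $t\in[4^{-w-1}\mu,\ \mu/16]$ such that
$\Sigma_t(x)$ and $\Sigma_{4t}(x)$ have the same dimension at $x$. Let $\Phi$ be
a common component of these sets passing through $x$.

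An invariant section of $jL$ with multiplicity greater than $4tj$ at $x$ has
multiplicity at least $3tj$ along $\Phi$. This is the differentiation lemma
\cite[Proposition~2.3]{EKL}: the section moves in a family together with $x$,
and its derivatives of order at most $3tj$ with respect to the parameter still
vanish on $\Phi$. Hence $\Sigma_t(y)\subset\Sigma_{4t}(x)$ for a very general
$y\in\Phi$, and $\Phi$ is the only component of $\Sigma_t(y)$ through $y$. Such
a point $y$ is very general in $W$. Therefore, the varieties $\Phi$ are the
fibers of a fibration, which is $\hat G$-equivariant by construction. So $\Phi$
is of general type.

Let $l=\dim\Phi$, and let $N_\Phi\subset N$ be the stabilizer of $\Phi$. Choose
$j$ so that our sections of $jL$ cut out $\Sigma_{4t}(x)$. All $N$-translates of
$\Phi$ are components of this set. Intersect $w-l$ general sections one after
another, each time discarding the components that lie in the base locus. This
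gives
$$L^w\ge t^{w-l}\,[N:N_\Phi]\,(L^l\cdot\Phi).$$
If $l=0$, we are done. Otherwise, scaling an average of many general sections by
its log canonical threshold along $\Phi$, we get an effective divisor
$\Delta'\sim_\Q\lambda L$ with $\lambda\le w/t$ such that $\Phi$ is a log
canonical center of $(W,\Delta+\Delta')$. By adjunction
\cite[Theorem~1.2]{FH}, the pull-back of $(\kappa+\lambda)L$ to the
normalization of $\Phi$ is the sum of the canonical divisor, an effective
divisor, and the push-forward of a nef divisor. The group $N_\Phi$ acts
faithfully on $\Phi$, so Theorem~\ref{theorem:HMX} gives
$$v_0|N_\Phi|\le\vol(\Phi)\le(1+w/t)^l\,(L^l\cdot\Phi).$$
The two inequalities together prove the lemma.
\end{proof}

Now choose a $G$-equivariant fibration $Z\to B$ whose fibers are not of general
type and have the least possible dimension $m$. We may assume that its geometric
generic fiber $F$ is smooth and projective. Let $\hat G$ be the group of all
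semilinear automorphisms of $F$ that lift elements of $G$. It contains $N$ and
the absolute Galois group of $\C(B)$ as normal subgroups. By Galois descent and
the choice of $m$, the variety $F$ is $\hat G$-simple.

In the next three lemmas we assume that $F$ is \emph{not uniruled} and that
$q(F)=0$. Then $K_F$ is pseudo-effective \cite{BDPP}.

\begin{lemma}\label{lemma:powers}
For every $k$ the variety $W=F^k$ is $(\hat G\times\Sym_k)$-simple.
\end{lemma}
\begin{proof}
An equivariant fibration $\phi$ with a positive-dimensional base is given by an
invariant linear system without fixed components. Since $q(F)=0$, its class is
$M_W=\sum\mathrm{pr}_i^*M$ for a $\hat G$-invariant $M\in\Pic(F)$ with
$h^0(M)\ge2$. The Stein factorization of the map given by $|M|$ has fibers of
general type. As $K_F$ is pseudo-effective, it follows that $K_F+M$ is big.
Hence so is $K_W+M_W$.

Let $\tilde W\to W$ be a resolution of $\phi$. All exceptional divisors have
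positive discrepancy, and $K_W$ is pseudo-effective. So the pull-back of
$K_W+M_W$ is $\preceq CK_{\tilde W}+\phi^*M'$ for some $C>0$ and some divisor
$M'$ on the base. Restricting to a very general fiber, we see that this fiber is
of general type.
\end{proof}

Let $A$ be a $\hat G$-invariant ample class on $F$, and let $t>0$ be rational.
By \cite{BCHM} the divisor $K_F+tA$ has an ample model $F_t$, on which $\hat G$
acts. Its polarization is $L_t\sim_\Q K_{F_t}+\Delta$ with $\Delta\ge0$. Since
$K_F$ is not big, $L_t^m\to0$ as $t\to0$. Apply Lemma~\ref{lemma:volume} to
$L_t$ and the trivial group, take $t$ small, and rescale. We obtain an ample
$\Q$-divisor $L$ on $F_t$ with
$$K_{F_t}+\Delta\sim_\Q\kappa L,\qquad 0<\kappa\le1,\qquad 1\le L^m\le2,\qquad
\mu(F_t,1)\le C_1,$$
where $C_1$ is bounded. Let $\tilde F\to F_t$ be an $N$-equivariant resolution.

\begin{lemma}\label{lemma:multiplicity}
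Suppose that $(\Omega^1_{\tilde F})^{\otimes e}\otimes\OO(jL)$ has a non-zero
section vanishing to order at least $\nu$ at $l^m$ very general points. Then
$l(\nu-me)\le C_1(j+e)$.
\end{lemma}
\begin{proof}
Let $\hat F$ be the blow-up of the points, with total exceptional divisor $E$.
Then $\OO(\nu E-jL)$ embeds in $(\Omega^1_{\hat F})^{\otimes e}$. By \cite{CP},
all torsion-free quotients of $\Omega^1_{\hat F}$ have pseudo-effective
determinant. So for each movable curve class $\alpha$ the maximal slope of
$\Omega^1_{\hat F}$ is at most $K_{\hat F}\cdot\alpha$. Maximal slopes are
additive in tensor products \cite{GKP}, and \cite{BDPP} gives
$\nu E-jL\preceq eK_{\hat F}$. Add a small multiple of $L$, push forward to
$F_t$, and use $K_{F_t}+\Delta\sim_\Q\kappa L$. For every rational $\eta>0$ we
obtain an effective divisor $\Q$-linearly equivalent to $(j+e+\eta)L$, with
multiplicity at least $\nu-me$ at each of the points.

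It remains to show that if a line bundle has a section with multiplicity at
least $\nu'$ at $l^m$ very general points, then it has one with multiplicity at
least $l\nu'$ at a given smooth point. By semicontinuity, we may place the
points on the grid $\{\xi,2\xi,\ldots,l\xi\}^m$ in local coordinates
$y_1,\ldots,y_m$. The section then lies in the $\nu'$-th power of the ideal
generated by the functions $\prod_{a=1}^l(y_i-a\xi)$. As $\xi\to0$, these ideals
form a flat family with limit $(y_1^l,\ldots,y_m^l)^{\nu'}$. So a limit of
normalized sections has multiplicity at least $l\nu'$.
\end{proof}

\begin{lemma}\label{lemma:bounded}
The order of $N$ is bounded.
\end{lemma}
\begin{proof}
Below $j$ is large and divisible. Put $C_2=m+3C_1$ and $c_1=1/(2C_2)$. For
$i\le j$, Lemma~\ref{lemma:multiplicity} with $l=1$ shows that non-zero sections
of $S^i\Omega^1_{\tilde F}\otimes\OO(2jL)$ vanish to order at most $C_2j$ at a
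very general point. Hence
$$\sum_{i<c_1j}h^0\big(S^i\Omega^1_{\tilde F}\otimes\OO(2jL)\big)\le
(1+o(1))\frac{(c_1j)^m(C_2j)^m}{(m!)^2}.$$
The left side bounds the number of conditions for a section of $jL\boxtimes jL$
to vanish to order $c_1j$ along the diagonal of $\tilde F^2$. So the space of
such sections has asymptotically at least half the dimension of the space of all
sections.

Fix the least integer $l>12C_1/c_1$, and put $k=l^m+1$. Let $N$ act diagonally
on $\tilde F^k$, put $L_k=\sum\mathrm{pr}_i^*L$, and let $\mu=\mu(F_t^k,N)$. Let
$s_1,\ldots,s_R$ be a basis of $H^0(\tilde F^k,jL_k)^N$. Recall that in an
$N$-stable graded linear series that defines a birational map, invariants have
asymptotic density $1/|N|$. Apply this to the complete series of $L_k$, and to
the big series of sections vanishing to order $c_1j$ along
$\Delta_i=\{x_1=x_i\}$. We see that for each $i\ge2$ the basis can be chosen so
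that at least $R/3$ of its elements vanish to order at least $c_1j$ along
$\Delta_i$.

Consider the generalized Wronskians $\det(\partial^{\beta_a}s_b)_{a,b}$ in local
coordinates. Let $e$ be the least value of $\sum|\beta_a|$ for which one of them
is not identically zero. Invariant sections are determined by their jets of
order $\lfloor\mu j\rfloor$ at a very general point, so $e\le\mu jR$. By the
minimality of $e$, the Wronskians of total order $e$ transform as a tensor. They
give a non-zero section of
$$(\Omega^1_{\tilde F^k})^{\otimes e}\otimes\OO(jRL_k),$$
which is independent of the basis up to a scalar. It therefore vanishes to order
at least $c_1jR/3-e$ along \emph{all} the $\Delta_i$.

Restrict this section to $\tilde F\times\{(x_2,\ldots,x_k)\}$ for very general
$x_2,\ldots,x_k$. We obtain a non-zero section of
$(\Omega^1_{\tilde F})^{\otimes e'}\otimes\OO(jRL)$ with $e'\le e$, vanishing to
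at least the same order at these $l^m$ points. Lemma~\ref{lemma:multiplicity}
gives
$$l\big(c_1/3-(m+1)\mu\big)\le C_1(1+\mu).$$
By the choice of $l$ this forces $\mu>c_1/(6m+6)$. Since $k$ and $L_k^{km}$ are
bounded, Lemmas~\ref{lemma:powers} and~\ref{lemma:volume} bound $|N|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:special}]
By Lemma~\ref{lemma:bounded}, two cases remain.

Suppose that $q(F)>0$. The Stein factorization of the Albanese map of $F$ has
fibers $\Phi$ of general type, and its base has non-negative Kodaira dimension.
Hence $\kappa(F)\ge\dim\Phi\ge0$ by \cite{Kollar}. The fibers of the Iitaka
fibration are not of general type, so its base is a point. Thus
$\kappa(F)=\dim\Phi=0$, and $F$ is birational to an abelian variety by
\cite{Kawamata}. So the generic fiber is birational to its Albanese torsor. The
quotient of $N$ by its translations embeds in $\GL_{2m}(\Z)$, and has bounded
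order by Minkowski's theorem.

Suppose that $F$ is uniruled. Run a $G$-equivariant Minimal Model Program over
$B$, see \cite{BCHM}. By the choice of $m$, we may then assume that $F$ is a
terminal Fano variety. By \cite{Birkar}, a bounded multiple of $-K_F$ embeds $F$
in a projective space $\P(M)$ of bounded dimension, where it is cut out by
equations of bounded degree. The group $N$ acts linearly on $M$. By the theorems
of Jordan and Chermak--Delgado, it has a characteristic abelian subgroup $N_1$
of bounded index.

Let $T\supset N_1$ be the group of elements of $\GL(M)$ that preserve $F$ and
are scalar on each $N_1$-isotypic component. It is cut out in a diagonal torus
by characters with bounded exponents, so $[T:T^0]$ is bounded. The image $\AA$
of $T^0$ in $\Aut(F)$ is a torus normalized by $\hat G$, and it contains a
subgroup of bounded index in $N$. If $\AA$ is trivial, we are in case~(i).
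Otherwise its orbits are the fibers of a $\hat G$-equivariant fibration and are
not of general type. So there is a dense orbit, and we are in case~(ii).
\end{proof}

A compositum of two function fields of general type is again of general type.
Indeed, the fibers of its projection to one factor sweep out the other factor,
so they are of general type, and \cite{Kollar} applies. Thus $\C(Z)$ has a
largest subfield of general type, which we denote by $\C(Z)_{\mathrm{gt}}$.

\begin{corollary}\label{corollary:exponent}
Let a finite group of exponent at most $e$ act faithfully on $Z$ and trivially
on $\C(Z)_{\mathrm{gt}}$. Then its order is bounded in terms of $e$ and
$\dim Z$.
\end{corollary}
\begin{proof}
If $Z$ is of general type, the group is trivial. Otherwise apply
Proposition~\ref{proposition:special}. A finite group of translations has at
most $2\dim Z$ generators, so $|N|$ is bounded in terms of $e$ and $\dim Z$.
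Since $\C(B)_{\mathrm{gt}}\subset\C(Z)_{\mathrm{gt}}$, we conclude by induction
on the dimension.
\end{proof}

\section{Product actions}
\label{section:products}

In this section $G$ acts faithfully on an $n$-dimensional variety $Z$ of general
type. We assume that $Z$ is \emph{minimal}: the group $G$ does not act
faithfully on any invariant subfield of $\C(Z)$ of smaller transcendence degree.
Further, $G$ is a primitive permutation group preserving a product structure
$\Omega=\Gamma^k$ with $|\Gamma|\le c$. The stabilizer of $v\in\Omega$ is
denoted by $H_v$. Put $\eps_0=\eps(n,1/2)$, in the notation of
Corollary~\ref{corollary:sparse}.

\begin{proposition}\label{proposition:products}
There are constants $\gamma=\gamma(n,c)>0$ and $k_0=k_0(n,c,r)$ with the
following property. Suppose that $k\ge k_0$, that $G$ does not involve $\Alt_r$,
and that $\fpr(g)>\eps_0$ for some $g\neq1$. Then $K_{H_v}\succeq\gamma K_Z$ for
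all $v$.
\end{proposition}

Let $\Lambda$ be a system of blocks for the action of $G$ on the $k$
coordinates, and let $N$ be the kernel of the action on $\Lambda$. For
$I\subset\Lambda$, let $\Omega_I$ be the product of the factors $\Gamma$ that
belong to the blocks in $I$. For $A\subset N$, let $A_{(I)}$ be the kernel of
the action of $A$ on $\Omega_I$. We first show that a few blocks already produce
a variety of general type.

\begin{lemma}\label{lemma:few-blocks}
Suppose that some non-trivial element of $N$ has a fixed point in $\Omega$.
There is a number $i_1$, depending only on $n$, $c$ and the size of the blocks,
such that if $|\Lambda|\ge i_1$, then $Z/N_{(I)}$ is of general type for some
$I$ with $|I|\le i_1$.
\end{lemma}
\begin{proof}
The exponent of $N$ is bounded in terms of $c$ and the size of the blocks.
Choose $i_0$ so that $2^{i_0}$ exceeds the corresponding bound of
Corollary~\ref{corollary:exponent}, and put $i_1=2^{n+1}i_0$.

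The field $\mathcal K_I=\C(Z/N_{(I)})_{\mathrm{gt}}$ grows with $I$. The maximum
of its transcendence degree over $|I|=2^ji_0$ takes the same value for two
consecutive $j\in\{0,\ldots,n+1\}$. Let $I$ attain it for the smaller $j$. For
every $g\in G$, the field $\mathcal K_{I\cup gI}$ is then algebraic over both
$\mathcal K_I$ and $g\mathcal K_I$. So the algebraic closure $\mathcal K$ of
$\mathcal K_I$ in $\C(Z)$ is $G$-invariant. If it has transcendence degree $n$,
we are done.

Otherwise the kernel $G'$ of the action on $\mathcal K$ is non-trivial, by
minimality. Since $G$ is primitive, $G'$ is transitive on $\Omega$. If
$G'\cap N=1$, then $N$ centralizes a transitive group and so acts freely, which
is false. Hence $G'\cap N$ is transitive too. Its image in $N/N_{(I)}$ thus has
order at least $|\Omega_I|\ge2^{i_0}$. This image acts faithfully on $Z/N_{(I)}$
and trivially on $\mathcal K_I$, contradicting the choice of $i_0$.
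\end{proof}

The next lemma is the main step. It is essential that its constant does not
depend on the size of the blocks.

\begin{lemma}\label{lemma:independence}
There is $\gamma=\gamma(n,c)>0$ with the following property. Suppose that
$|\Lambda|\ge n^2/\eps_0$, and let $A\subset N$ be a subgroup such that $Z/A$ is
of general type. Then $K_{A\cap H_v}\succeq2\gamma K_Z$ for some $v\in\Omega$.
\end{lemma}
\begin{proof}
We write $x\gg y$ if $x$ is at least $y$ times a positive constant depending
only on $n$ and $c$. Theorem~\ref{theorem:HMX}, applied to a smooth model of
$Z/A$, gives an $A$-invariant generically finite morphism $\pi\colon Z\to\P^n$
with $h\preceq m_0K_A$. We use the notation of~\S\ref{section:preliminaries} for
this $\pi$. Choose a metric on $\OO(D)$ with curvature $\theta_D$, and put
$$\omega=\pi^*\omega_{FS},\qquad\theta=2\theta_D+\omega,\qquad
\rho=2\log\|s_D\|.$$
For $B\subset A$ let $u_B=\max(-\log\delta_B,0)$. By
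Lemma~\ref{lemma:radius}(i), the function $u_B+\rho$ extends to a $\theta$-psh
function on $Z$. For a psh function $u\le u_1+O(1)$ on $Z^\circ$ put
$$T(u)=\omega+dd^cu,\qquad m(u)=\int_{Z^\circ}T(u)^n=\int_Z\theta_{u+\rho}^n.$$
Then $m$ is monotone in $u$, and $m(tu)\ge t^nm(u)$ for $0\le t\le1$. If
$u\ge u^{(i)}$ for $i=1,\ldots,n$, then comparing $u$ with the average of the
$u^{(i)}$ gives
\begin{equation}\label{eq:mixed}
m(u)\ge n^{-n}\int T(u^{(1)})\wedge\ldots\wedge T(u^{(n)}).
\end{equation}

\smallskip
\emph{Step 1: masses and volumes.}
We claim that
\begin{equation}\label{eq:mass-volume}
\vol(K_Z)\gg m(u_1),\qquad m(u_B)\ge n^{-n}\vol(K_B).
\end{equation}
The first inequality holds because $m(u_1)\le\vol(2D+h)$ and $h\preceq m_0K_Z$.
For the second, write a basis of the $j$-canonical forms on a smooth model of
$Z/B$ as $\varphi_i\,(dx_1\wedge\ldots\wedge dx_n)^j$, with $\varphi_i$
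holomorphic on $U_B$. The functions $|\varphi_i|^{2/j}$ are integrable. The
sub-mean value inequality on balls of radius $\exp(-u_B)$ shows that
$$w=\frac1{2j}\log\sum|\varphi_i|^2\le nu_B+O(1).$$
Thus $m(u_B)\ge m(w/n)\ge n^{-n}\int(dd^cw)^n$. The last integral is the moving
self-intersection number on $Z$ of this linear system, divided by $j^n$. By
Fujita approximation and~\eqref{eq:volume}, it tends to $\vol(K_B)$.

\smallskip
\emph{Step 2: disjoint sets of blocks with large mass.}
For non-empty $J\subset\Lambda$ write $u_{(J)}=u_{A_{(J)}}$. By
Lemma~\ref{lemma:radius}(ii), one has
$u_{(J)}=\max_{\lambda\in J}u_{(\{\lambda\})}$. We construct disjoint sets
$J_1,\ldots,J_n\subset\Lambda$ with
$$|J_i|\le\eps_0|\Lambda|/n,\qquad m(u_{(J_i)})\gg\vol(K_Z).$$

Suppose that $J_1,\ldots,J_{i-1}$ are chosen, and let $\Lambda'$ be the
complement of their union. A non-trivial element of $B=A_{(\Lambda')}$ is
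supported in the blocks of $\Lambda\setminus\Lambda'$. Since $G$ is transitive
on $\Lambda$, the set $B\setminus\{1\}$ is $\eps_0$-sparse.
Corollary~\ref{corollary:sparse} gives $K_B\succeq\frac12K_Z$, and so
$m(u_{(\Lambda')})\gg\vol(K_Z)$ by~\eqref{eq:mass-volume}.

Let $S_1,\ldots,S_n$ be independent uniformly random subsets of $\Lambda'$ of
size $\lfloor\eps_0|\Lambda|/n^2\rfloor$, and let $J$ be their union. Each
$\lambda\in\Lambda'$ lies in $S_1$ with probability at least $\eps_0/(2n^2)$. By
the formula for $u_{(J)}$ as a maximum, we have pointwise
$$\E\,u_{(S_1)}\ge\frac{\eps_0}{2n^2}\,u_{(\Lambda')}.$$
Now~\eqref{eq:mixed}, independence and multilinearity give
$$\E\,m(u_{(J)})\ge n^{-n}\,m\big(\E\,u_{(S_1)}\big)\gg\vol(K_Z).$$
Some value of $J$ can therefore serve as $J_i$.

\smallskip
\emph{Step 3: a random point of $\Omega$.}
Let $v\in\Omega$ be uniformly random. Let $u_{i,v}$ be the function $u_B$, where
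$B\subset A$ is the stabilizer of the projection of $v$ to $\Omega_{J_i}$. The
functions $u_{1,v},\ldots,u_{n,v}$ are independent, and all of them are at most
$u_{A\cap H_v}$. We claim that
$$\E\,u_{i,v}\ge u_{(J_i)}/c.$$
Fix $z\in Z^\circ$, and put $R_0=\delta_{A_{(J_i)}}(z)$. If $R_0=\delta_A(z)$,
then $u_{i,v}(z)=u_{(J_i)}(z)$ for all $v$. Otherwise take
$R_0<R<\delta_A(z)$. By Lemma~\ref{lemma:radius}(ii), the group $A(z,R)$ acts
non-trivially on $\Omega_{J_i}$. By~\eqref{eq:support} it moves the projection
of $v$ with probability at least $1/c$, and in that event
$u_{i,v}(z)\ge\max(-\log R,0)$. Letting $R\to R_0$ proves the claim.

By~\eqref{eq:mixed}, independence, Theorem~\ref{theorem:psh}(ii)
and~\eqref{eq:mass-volume},
\begin{multline*}
\E\,m(u_{A\cap H_v})\ge
n^{-n}\int T(\E\,u_{1,v})\wedge\ldots\wedge T(\E\,u_{n,v})\\
\gg\prod_i m(u_{(J_i)})^{1/n}\gg m(u_1).
\end{multline*}
Fix $v$ such that $B=A\cap H_v$ satisfies $m(u_B)\gg m(u_1)$.

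\smallskip
\emph{Step 4: back to divisors.}
By Theorem~\ref{theorem:psh}(iii), there are a constant $b=b(n,c)>1$ and a
$\theta$-psh function $\psi$ with
$$\psi+(b-1)(u_1+\rho)\le b(u_B+\rho).$$
Let $R'$ be the part of $R_A$ that has no common components with $D_A$. At a
general point of a component $E$ of $R'$ the map $Z/A\to\C^n$ is \'etale. So
there $\delta_1=O(|s|^{|A_E|})$, where $s$ is an equation of $E$. Since also
$u_1\ge0$, the divisorial Lelong numbers of $u_1+\rho$ are at most the
coefficients of $2D-R'$. Those of $u_B+\rho$ are at least the coefficients of
$2D-2D_B$, by Lemma~\ref{lemma:radius}(i). Hence those of $\psi$ are at least
the coefficients of $2D-2bD_B+(b-1)R'$. As $[\theta]=2D+h$, we get
$$(b-1)R'\preceq h+2bD_B.$$
A component $E$ of $D_A$ has coefficient at least $|A_E|$ in $D_A$. Therefore
$$K_Z\preceq D\le2D_A+R'\le2D_B+R'.$$
Finally, $D_B\sim K_B+(n+1)h$ and $h\preceq m_0K_A\le m_0K_B$. Altogether
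$K_Z\preceq CK_B$ with $C=C(n,c)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:products}]
Take $\gamma$ from Lemma~\ref{lemma:independence}, and put
$\eps=\min(\eps(n,\gamma),\eps_0)$. By~\eqref{eq:support} there is $s=s(n,c)$
such that $\fpr(g)\le\eps$ whenever the support of $g$ has more than $s$
elements. Let $\Lambda$ be the system of blocks given by
Lemma~\ref{lemma:blocks} for this $s$. The blocks have bounded size, so
$|\Lambda|$ is as large as we wish if $k_0$ is large.

The group $N$ contains every element whose support has at most $s$ elements. In
particular, it contains the given element with $\fpr(g)>\eps_0$. By
Lemma~\ref{lemma:few-blocks}, there is a set $I$ of bounded size such that $Z/A$
is of general type for $A=N_{(I)}$. By Lemma~\ref{lemma:independence}, one has
$K_{A\cap H_v}\succeq2\gamma K_Z$ for some $v$.

We check that $H_v\setminus A$ is $\eps$-sparse. If the elements of a conjugacy
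class have support larger than $s$, then at most a proportion $\eps$ of them lie
in $H_v$. Otherwise the class lies in $N$, and at most a proportion
$s|I|/|\Lambda|$ of it lies outside $A$. This is at most $\eps$ if $k_0$ is
large. Corollary~\ref{corollary:sparse} now gives
$$K_{H_v}\succeq K_{A\cap H_v}-\gamma K_Z\succeq\gamma K_Z.$$
Since the groups $H_v$ are conjugate, this holds for all $v$.
\end{proof}

\section{Proof of Theorem~\ref{theorem:main}}
\label{section:proofs}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Choose a reduction with $n_0=\dim Z_0$ least possible. Then $1\le n_0\le n$, and
$Z_0$ is minimal in the sense of~\S\ref{section:products}. We may take $Z_0$
smooth and projective with a regular action of $G$, see
\cite[Lemma-Definition~3.1]{PS14}. Put $X_0=Z_0/H$.

Suppose that $Z_0$ is not of general type, and apply
Proposition~\ref{proposition:special}. The kernel $N$ is non-trivial by
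minimality. Since $G$ is primitive, $N$ is transitive, and so $|N|\ge d$. For
large $d$ we are thus in case~(ii) of that proposition, and the translations in
$N$ form a non-trivial abelian normal subgroup $V\subset G$. Such a subgroup of
a primitive group is elementary abelian and regular, so $G=V\rtimes H$. Being a
finite subgroup of $\AA$, it has rank at most $2n$. This gives~(i).

Suppose that $Z_0$ is of general type, and put $\eps_0=\eps(n_0,1/2)$. If
$\fpr(g)\le\eps_0$ for all $g\neq1$, then $H\setminus\{1\}$ is $\eps_0$-sparse,
and $K_H\succeq\frac12K_{Z_0}$ by Corollary~\ref{corollary:sparse}. Otherwise,
by Lemma~\ref{lemma:product-structure} the group $G$ preserves a product
structure $\Gamma^k$ with $|\Gamma|$ bounded in terms of $n$ and $r$. Since
$d=|\Gamma|^k$ is large, so is $k$, and
Proposition~\ref{proposition:products} applies. In both cases
$K_H\succeq\gamma K_{Z_0}$ for some $\gamma=\gamma(n,r)>0$.
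By~\eqref{eq:volume} and Theorem~\ref{theorem:HMX},
$$\vol(X_0)=\frac{\vol(K_H)}{|H|}\ge\gamma^{n_0}\frac{\vol(Z_0)}{|H|}\ge
\gamma^{n_0}v_0\,d.$$
This gives~(ii).

Finally, a fixed variety $X$ dominates only finitely many varieties of general
type up to birational equivalence \cite[Corollary~1.4]{HM}. So in case~(ii) the
volume of $X_0$ is bounded in terms of $X$, which bounds $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:RC}]
A rationally connected variety does not dominate a positive-dimensional variety
of general type. So case~(ii) of Theorem~\ref{theorem:main} does not occur.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{corollary:radicals}
and~\ref{corollary:factors}]
Write the map as a composition of indecomposable ones. All intermediate
varieties are rationally connected, and the monodromy groups of the factors are
subquotients of $G$. So Theorem~\ref{theorem:RC} applies to each factor. With
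$r=5$ this gives Corollary~\ref{corollary:radicals}. In general, $G$ embeds in
the iterated wreath product of the monodromy groups of the factors. Each of
these has bounded order, or lies in $(\Z/p\Z)^m\rtimes\GL_m(\F_p)$ with
$m\le2n$. This gives Corollary~\ref{corollary:factors}.
\end{proof}

\section{Discussion}
\label{section:discussion}

The main problem left open concerns the first alternative in
Theorem~\ref{theorem:RC}.

\begin{question}
Let $X$ be rationally connected of dimension $n$. Is every non-abelian
composition factor of the monodromy group of a map $X\dashrightarrow Y$
alternating, of order bounded in terms of $n$, or a subquotient of some
$\GL_{2n}(\F_p)$?
\end{question}

This would be the full analog of the Guralnick--Thompson conjecture. A typical
group we cannot exclude is $\mathrm{Sp}_{2g}(\F_2)$ acting on non-zero vectors,
with $g$ large. Transvections fix about half of the points, so
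Corollary~\ref{corollary:sparse} does not apply. There is also no product
structure to provide the independence used in Lemma~\ref{lemma:independence}.

\begin{question}
How does the least possible $d(n,r)$ grow with $n$ and $r$?
\end{question}

Proposition~\ref{proposition:sparse} is explicit. The geometric constants that
we have not made explicit come from Theorem~\ref{theorem:HMX} and from the
boundedness of Fano varieties.

\begin{question}
Does Corollary~\ref{corollary:radicals} hold for separable maps from $\P^n$ in
characteristic $p$ whose monodromy groups have order prime to $p$?
\end{question}

A first step would be an algebraic proof of
Proposition~\ref{proposition:sparse}.

\begin{thebibliography}{99}

\bibitem{AI} F.~Ambro, A.~Ito, \emph{Successive minima of line bundles}, Adv.
Math. 365 (2020).

\bibitem{Birkar} C.~Birkar, \emph{Singularities of linear systems and
boundedness of Fano varieties}, Ann. of Math. 193 (2021).

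\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan, \emph{Existence of
minimal models for varieties of log general type}, J. Amer. Math. Soc. 23
(2010).

\bibitem{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un, T.~Peternell, \emph{The
pseudo-effective cone of a compact K\"ahler manifold and varieties of negative
Kodaira dimension}, J. Algebraic Geom. 22 (2013).

\bibitem{BEGZ} S.~Boucksom, P.~Eyssidieux, V.~Guedj, A.~Zeriahi,
\emph{Monge--Amp\`ere equations in big cohomology classes}, Acta Math. 205
(2010).

\bibitem{Cameron} P.~Cameron, \emph{Permutation groups}, Cambridge University
Press, 1999.

\bibitem{CP} F.~Campana, M.~P\u{a}un, \emph{Foliations with positive slopes and
birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129
(2019).

\bibitem{DDL1} T.~Darvas, E.~Di~Nezza, C.~H.~Lu, \emph{Log-concavity of volume
and complex Monge--Amp\`ere equations with prescribed singularity}, Math. Ann.
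379 (2021).

\bibitem{DDL2} T.~Darvas, E.~Di~Nezza, C.~H.~Lu, \emph{The metric geometry of
singularity types}, J. Reine Angew. Math. 771 (2021).

\bibitem{EKL} L.~Ein, O.~K\"uchle, R.~Lazarsfeld, \emph{Local positivity of
ample line bundles}, J. Differential Geom. 42 (1995).

\bibitem{FM} D.~Frohardt, K.~Magaard, \emph{Composition factors of monodromy
groups}, Ann. of Math. 154 (2001).

\bibitem{FH} O.~Fujino, K.~Hashizume, \emph{Adjunction and inversion of
adjunction}, arXiv:2105.14531.

\bibitem{GSS} D.~Gluck, \'A.~Seress, A.~Shalev, \emph{Bases for primitive
permutation groups and a conjecture of Babai}, J. Algebra 199 (1998).

\bibitem{GKP} D.~Greb, S.~Kebekus, T.~Peternell, \emph{Movable curves and
semistable sheaves}, Int. Math. Res. Not. (2016).

\bibitem{GS} R.~Guralnick, J.~Saxl, \emph{Generation of finite almost simple
groups by conjugates}, J. Algebra 268 (2003).

\bibitem{GT} R.~Guralnick, J.~Thompson, \emph{Finite groups of genus zero}, J.
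Algebra 131 (1990).

\bibitem{HM} C.~Hacon, J.~McKernan, \emph{Boundedness of pluricanonical maps of
varieties of general type}, Invent. Math. 166 (2006).

\bibitem{HMX} C.~Hacon, J.~McKernan, C.~Xu, \emph{On the birational
automorphisms of varieties of general type}, Ann. of Math. 177 (2013).

\bibitem{HK} J.-M.~Hwang, J.~Keum, \emph{Seshadri-exceptional foliations}, Math.
Ann. 325 (2003).

\bibitem{Kawamata} Y.~Kawamata, \emph{Characterization of abelian varieties},
Compositio Math. 43 (1981).

\bibitem{Kollar} J.~Koll\'ar, \emph{Subadditivity of the Kodaira dimension:
fibers of general type}, Adv. Stud. Pure Math. 10 (1987).

\bibitem{LS} M.~Liebeck, J.~Saxl, \emph{Minimal degrees of primitive permutation
groups, with an application to monodromy groups of covers of Riemann surfaces},
Proc. London Math. Soc. 63 (1991).

\bibitem{NZ} D.~Neftin, M.~Zieve, \emph{Monodromy groups of indecomposable
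coverings of bounded genus}, preprint (2024); \emph{Monodromy groups of product
type}, arXiv:2403.17168.

\bibitem{OpenAI} OpenAI, \emph{Uniform indices for semi-log-canonical log
Calabi--Yau pairs}, preprint (2026), github.com/openai/math.

\bibitem{PS14} Yu.~Prokhorov, C.~Shramov, \emph{Jordan property for groups of
birational selfmaps}, Compositio Math. 150 (2014).

\bibitem{PS16} Yu.~Prokhorov, C.~Shramov, \emph{Jordan property for Cremona
groups}, Amer. J. Math. 138 (2016).

\bibitem{Ritt} J.~F.~Ritt, \emph{On algebraic functions which can be expressed
in terms of radicals}, Trans. Amer. Math. Soc. 24 (1922).

\bibitem{Stacks} \emph{The Stacks project}, section ``Affineness of complement
of ramification locus''.

\bibitem{WN} D.~Witt~Nystr\"om, \emph{Monotonicity of non-pluripolar
Monge--Amp\`ere masses}, Indiana Univ. Math. J. 68 (2019).

\end{thebibliography}

\end{document}
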